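# Modular heights of K-semistable Fano varieties: a universal lower bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Odaka's modular height is bounded below on all metrized integral models of all K-semistable $\mathbb Q$-Fano varieties of a given dimension, over all number fields. Nothing is assumed about reductions or automorphisms. The normalized bound is logarithmic in the anticanonical volume, and this order is optimal. For normal models, the height conjecture of Andreasson–Berman follows up to a dimensional constant, and it follows exactly when the volume is small.

## 1. Introduction

*Stability of the general fibre should force positivity of the family.* For Fano varieties over a complex curve this is a theorem: the CM degree is non-negative once the general fibre is K-semistable [CP], [XZ]. Over a ring of integers, the part of the CM degree is played by Odaka's modular height $h_K(\mathcal X,\mathcal L,h)$ [Od]. Its infimum over all metrized models is meant to generalize the Faltings height, so one first needs this infimum to be finite.

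Odaka obtains finiteness by exhibiting a minimizer [Od, Theorems 1.1(5), 2.14, 3.14]. In the Fano case he needs a model whose alpha invariant is at least $n/(n+1)$ at every prime. He conjectures that K-semistability of the generic fibre is enough for finiteness [Od, Conjecture 3.13]. We prove this for Fano varieties, in a uniform way.

**Theorem 1.1.** *For every $n\ge1$ there is a constant $C_n$ as follows. Let $X$ be an $n$-dimensional $\mathbb Q$-Fano variety over a number field $K$, and put $V=(-K_X)^n$.*

1. *If $X$ is K-semistable, every metrized model of $(X,-K_X)$, over any finite extension of $K$, satisfies*
$$\frac{h_K(\mathcal X,\mathcal L,h)}{(n+1)V^2}\ \ge\ -C_n\log\Big(2+\frac1V\Big).$$
2. *If $X$ is not K-semistable, $h_K$ is unbounded below on these models.*
3. *For $n\ge2$ there are K-semistable $X$ with $V\to0$, and models of them, for which the left side in (1) is at most $-\log(1/V)+C_n$.*

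Behind (1) lies an upper bound for ordinary heights. For a model over $\mathcal O_K$ with metric $\phi$, put
$$\hat h(\overline{\mathcal L})=\frac{\overline{\mathcal L}^{\,n+1}}{(n+1)V[K:\mathbb Q]} .$$
Let $Z$ be the vertical divisor of the rational section $1$ of $\mathcal L+K_{\mathcal X/\mathcal O_K}$.

**Theorem 1.2.** *Let $X$ be K-semistable. Suppose that every closed fibre has a component whose coefficient in $Z$ is $\le0$. Suppose also that the measure $e^{-2\phi}$ has mass $\ge1$ for each embedding $K\to\mathbb C$. Then*
$$\hat h(\overline{\mathcal L})\le C_n\log(2+1/V).$$

**Corollary 1.3.**

- *A $\mathbb Q$-Fano variety is Arakelov K-semistable in the sense of [Od] if and only if it is K-semistable. In that case $h_K\ge-C_n$.*
- *A normal arithmetic Fano variety with K-semistable generic fibre and a volume-normalized semipositive metric satisfies*
$$(\overline{-K_{\mathcal X/\mathcal O_K}})^{n+1}\le C_n[K:\mathbb Q]\,V\log(2+1/V)\le C_n'[K:\mathbb Q].$$
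- *There is $\varepsilon_n>0$ such that, if $V\le\varepsilon_n$, this height divided by $[K:\mathbb Q]$ is strictly smaller than that of $\mathbb P^n_{\mathbb Z}$ with its volume-normalized Fubini–Study metric.*

The closest earlier results are the following. Hattori–Odaka [HO] extend Odaka's minimization theorem to models whose reductions all satisfy a Frobenius version of special K-semistability. Andreasson–Berman [AB1] bound the height on each *fixed* model, and conjecture that $\mathbb P^n_{\mathbb Z}$ maximizes it among all K-semistable arithmetic Fano varieties. They prove a bound of our shape, with explicit constants, for canonical toric models. They prove the conjecture in many toric cases and for diagonal hypersurfaces [AB2].

For general polarizations the first item of the corollary is false, since Tian–Zhang [TZ, Theorem 4.1] construct a K-semistable surface with K-energy unbounded below. Note also that for $n\ge2$ the varieties in Theorem 1.1(1) do not form a bounded family.

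As in [CP], [XZ], we test K-semistability on a filtration of the anticanonical ring, here the filtration by successive minima (cf. [BC]). Those papers then use semipositivity of direct images. We replace it by an iteration of Wronskians, which preserve integrality at all primes at once. The use of Wronskians for positivity goes back to Arakelov [Ar], in the case of curves.

Section 2 proves Theorem 1.2 and Theorem 1.1(1). The iteration (§§2.2–2.3) costs the logarithm of the degree of the sections involved, and §§2.4–2.7 reduce this degree to a power of $2+1/V$. Section 3 proves the other assertions and says what remains open.

### 1.1. Notations and conventions

1. A $\mathbb Q$-Fano variety is geometrically integral, projective and klt, with $L:=-K_X$ ample. A model is a normal flat projective scheme with a relatively ample $\mathbb Q$-line bundle extending $L$. The class $K_{\mathcal X/\mathcal O_K}$ is that of the relative dualizing sheaf.

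2. The letters $C,c$ denote positive constants **depending only on $n$**, which may change from line to line. We put $\Lambda=2+1/V$.

3. Metrics are written additively, so the length of $s$ is $|s|e^{-\phi}$. A *metric* on a positive rational multiple of $L$ means a bounded psh metric on each $X_\iota$, where $\iota:K\to\mathbb C$. Metrics on models are also continuous and conjugation invariant. Where $h_K$ occurs, they are as in [Od, §1.1].

4. A metric $\chi$ on $L$ defines a finite measure $e^{-2\chi}$. Let $\mu_\chi$ be its normalization to mass one on each $X_\iota$. It has $L^{1+\epsilon}$ density on a resolution. So compactness of quasi-psh functions gives, for all psh $\psi$ on $L$,
$$\sup_{X_\iota}(\psi-\chi)\le\int_{X_\iota}(\psi-\chi)\,d\mu_\chi+\mathrm{const}(\chi).\tag{1.1}$$

5. For K-semistable $X$ we have $\alpha(X)\ge1/(n+1)$ and $\lim\delta_m(X)\ge1$, where $\delta_m$ is the infimum of the log canonical thresholds of $m$-basis type divisors [FO], [BlJ]. Hence a nonzero section of $mL$ has multiplicity at most $n(n+1)m$ at a smooth point. In particular $r_m:=h^0(X,mL)\le C(m+1)^n$ and $V\le C$.

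## 2. Wronskians and the height inequality

### 2.1. General preparations

#### 2.1.1. From heights to modular heights

We first deduce Theorem 1.1(1) from Theorem 1.2. This is the comparison of the arithmetic Mabuchi and Ding functionals in [AB1]. If $\omega$ is the curvature of $\phi$, the definition of $h_K$ reads
$$\frac{h_K}{(n+1)V^2}=-\hat h(\overline{\mathcal L})+\frac1{V[K:\mathbb Q]}\Big((\mathcal L^n\cdot Z)+\frac12\sum_\iota\int_{X_\iota}\log\frac{\omega^n}{c\,e^{-2\phi}}\ \omega^n\Big).\tag{2.1}$$
Here $c$ records the convention for the metric on $K_X$.

The right side is unchanged by rescaling the metric or by adding rational multiples of fibres to $\mathcal L$. So we may assume that each $\int_{X_\iota}e^{-2\phi}$ equals $1$, that $Z\ge0$, and that $Z$ omits a component of every fibre. By Jensen's inequality, (2.1) is then at least $-\hat h+\frac12\log(V/c)$, and Theorem 1.2 applies.

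#### 2.1.2. An integral structure

For the rest of Section 2, fix data as in Theorem 1.2 and call the metric $\phi_0$. Adding non-negative constants to $\phi_0$ only increases $\hat h$, so we assume $\int_{X_\iota}e^{-2\phi_0}=1$ for all $\iota$.

Finite base change followed by normalization preserves $\hat h$. It also preserves the hypothesis on $Z$, since the relative canonical divisor can only decrease (cf. [Od, Proposition 2.17]). By the reduced fibre theorem [BLR], we may therefore assume that all fibres are geometrically reduced.

Let $\mathcal U$ be the smooth locus of $\mathcal X/\mathcal O_K$, minus the components having positive coefficient in $Z$. It surjects onto $\operatorname{Spec}\mathcal O_K$ and has geometrically irreducible generic fibre $X_{\rm reg}$. By Rumely's theorem [MB], it has a section $P$ after a further finite base change. Put
$$\mathcal R_m=H^0(\mathcal U,-mK_{\mathcal U/\mathcal O_K}).$$
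Then $H^0(\mathcal X,m\mathcal L)\subset\mathcal R_m$ for divisible $m$. For a metric $\phi$ on $L$, let $\|s\|_\phi=\max_\iota\sup|s|e^{-m\phi}$.

**Lemma 2.1.** *There is $M=M(\mathcal U,\phi)$ such that $\|s\|_\phi\ge e^{-Mm}$ for all $0\ne s\in\mathcal R_m$.*

*Proof.* The leading Taylor term of $s$ along $P$ is a nonzero element of the lattice $\operatorname{Sym}^j(P^*\Omega^1)\otimes P^*K^{-m}$, with $j\le n(n+1)m$. So its norm is at least $e^{-O(m)}$ at some $\iota$. By Cauchy's estimates, this norm is at most $e^{O(m)}\|s\|_\phi$. ∎

#### 2.1.3. An auxiliary place

Fix an embedding $K\subset\mathbb C$. Let $\mathbf k$ be the algebraically closed field of convergent Puiseux series in $t$, with $|t|=e^{-1}$. Put $F=\mathbf k(X)$ and $R_m=H^0(X_{\mathbf k},mL)$.

Call an absolute value on a function field over $\mathbf k$ *divisorial* if it extends that of $\mathbf k$ and has maximal residual transcendence degree. This property passes to subfields and to finite extensions. Let $\mathcal D$ be the set of divisorial absolute values of $F$. They correspond to reduced components of special fibres of normal models over a disc with coordinate $t^{1/p}$. Let $o\in\mathcal D$ correspond to the product model.

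Each $x\in\mathcal D$ extends to rational sections of all powers of $K_X$. Namely, we declare $|dy_1\wedge\dots\wedge dy_n|_x=1$ when the $y_i$ are units with algebraically independent residues. This is well defined, because such a form generates the relative canonical sheaf at the generic point of the component. The definition is compatible with finite field extensions, and
$$|dg_1\wedge\dots\wedge dg_n|_x\le\textstyle\prod|g_i|_x\qquad(g_i\in F).\tag{2.2}$$
If $s\in R_m$ and $|s|_o=1$, then
$$\log|s|_x=mA(x)-x(s).\tag{2.3}$$
Here $A(x)$ is the log discrepancy with respect to $(X\times\mathbb D,X\times0)$ and $x(s)$ is the vanishing order, both normalized by $x(t)=1$.

Inversion of adjunction and the bound on $\alpha(X)$ give $x(s)\le(n+1)mA(x)$. Thus $|\cdot|_x$ and $|\cdot|_o$ agree on $R_m$ up to $e^{O(m)}$, and $|\cdot|_x$ has an orthonormal basis.

Two diagonalizable norms have a common orthogonal basis. We write $\det_Y(|\cdot|/|\cdot|')$ for the ratio of the norms they induce on the determinant of a subspace $Y$. This ratio is multiplicative in exact sequences (cf. [BE]).

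For a metric $\phi$ on $L$, choose a $K$-basis $e_1,\dots,e_{r_m}\in\mathcal R_m$ realizing the successive minima of $\|\cdot\|_\phi$. Define a norm on $R_m$ by
$$\Big|\sum c_ie_i\Big|_\phi=\max|c_i|\,\|e_i\|_\phi .$$
We have $|s|_\phi\le\|s\|_\phi$ on $\mathcal R_m$, so these norms are submultiplicative. They are linearly bounded by Lemma 2.1 and finite generation. Put
$$\phi^\sharp(x)=\sup_{m,\ 0\ne s\in\mathcal R_m}\frac1m\log\frac{|s|_x}{\|s\|_\phi}\in\mathbb R\qquad(x\in\mathcal D).$$
Then
$$|s|_x\le e^{m\phi^\sharp(x)}|s|_\phi\qquad(s\in R_m).\tag{2.4}$$
We extend $\sharp$ to multiples of $L$ by homogeneity. It is monotone and superadditive, and it commutes with adding constants.

Taking limits along a fixed nonprincipal ultrafilter on the factorials, set
$$\beta(x)=\lim\frac{\log\det_{R_m}(|\cdot|_x/|\cdot|_o)}{mr_m},\qquad E=-\lim\frac{\log\det_{R_m}(|\cdot|_{\phi_0}/|\cdot|_o)}{mr_m}.$$

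**Lemma 2.2.** *On $\mathcal D$ we have $\beta\ge0$ and $\hat h\le E\le\phi_0^\sharp-\beta$.*

*Proof.* Take a basis that is orthonormal for $o$ and orthogonal for $x$. Its averaged divisor $B$ restricts to a basis type divisor on $X\times0$. By inversion of adjunction, $x(B)\le A(x)/\delta_m$. So (2.3) gives $\beta(x)\ge0$.

The arithmetic Hilbert–Samuel theorem [Zh] gives $\hat\chi_{\sup}(m\overline{\mathcal L})=\overline{\mathcal L}^{\,n+1}m^{n+1}/(n+1)!+o(m^{n+1})$. By Minkowski's second theorem, this is at most $-[K:\mathbb Q]\sum\log\|e_i\|_{\phi_0}+o(m^{n+1})$. Hence $\hat h\le E$. The last inequality is the determinant of (2.4). ∎

Put $\ell=\inf_{\mathcal D}\phi_0^\sharp$ and $D=\ell-E\ge0$. Since $\hat h\le\ell-D$, **it suffices to prove**
$$\ell\le D/2+C\log\Lambda.\tag{2.5}$$
We may assume $\ell\ge0$.

### 2.2. Wronskians

For $l,m\ge1$ put
$$N=\binom{n+l}n,\qquad \nu=\frac{lN}{n+1},\qquad\tau=\frac l{(n+1)m},\qquad\text{so that }\nu=\tau mN.$$
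We always assume $\tau\le1/2$. The determinant of the $l$-jets of $N$ sections of $mL$ is a section $\operatorname{Wr}(f_1,\dots,f_N)$ of $(mN-\nu)L$. In local coordinates $y$, with any local frame $g$ of $mL$, it equals
$$\det\big(\partial^\gamma(f_i/g)/\gamma!\big)_{i,\,|\gamma|\le l}\ g^N(dy)^\nu .$$
Since $\mathcal U$ is smooth, *Wronskians of elements of $\mathcal R_m$ lie in $\mathcal R_{mN-\nu}$.*

For sections $g_0,\dots,g_n$ of equal degree, put
$$J(g_0,\dots,g_n)=g_0^{n+1}\,d(g_1/g_0)\wedge\dots\wedge d(g_n/g_0).$$
The monomials of degree $l$ in the $g_i$, multiplied by a common section $g$, have Wronskian
$$\pm\, g^N J(g_0,\dots,g_n)^\nu.\tag{2.6}$$

We use the following form of the Ohsawa–Takegoshi theorem ([Oh, Theorem 4], [GZ]).

**(OT)** *Let $U$ be a Stein manifold of dimension $k$, and $\Phi$ a smooth psh weight on a line bundle. Let $y$ be coordinates centred at $P\in U$. Let $\Psi\le0$ be smooth off $P$, with $\Psi=k\log|y|^2+O(1)$ near $P$ and with $\Phi+2\Psi$ psh. If $(h_i)$ is an orthonormal basis of the twisted holomorphic top forms, the density of $\sum|h_i|^2e^{-\Phi}$ at $P$ is at least*
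$$c_k\big/\limsup_{s\to\infty}e^s\operatorname{vol}\{\Psi<-s\},$$
*the volume being taken near $P$ in the coordinates $y$.*

**Lemma 2.3.** *For each metric $\phi$ on $L$ there is a measure $\mathcal B_\phi$ of mass $\le1$ on each $X_\iota$, dominating a positive multiple of $e^{-2\phi}$, with the following property. Whenever $f_i\in H^0(X_\iota,mL)$ and $|f_i|\le e^{m\phi}$,*
$$|\operatorname{Wr}(f_1,\dots,f_N)|\le e^{mN\phi}\,(C\tau^{-n-2}\mathcal B_\phi)^{\nu/2}.$$

*Proof.* Let $B_k$ be the Bergman measure of $K_X+kL$ with weight $2k\phi$. Its mass is $r_{k-1}\le Ck^n$. Put $\mathcal B_\phi=C^{-1}\sum_{k\ge1}k^{-n-2}B_k$. The term $B_1$ is a multiple of $e^{-2\phi}$.

*Step 1.* Let $p_1,\dots,p_{N_j}$ be a basis of the forms of degree $j\ge1$ on $\mathbb C^n$. Let $\Delta_j$ be the modulus of its determinant in the monomial basis, and put $\nu_j=jN_j/n$. We claim that
$$\operatorname{vol}\{\textstyle\sum|p_i|^2<1\}\le C\Delta_j^{-2/\nu_j}.\tag{2.7}$$
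Write $\sum|p_i|^2=\sum e^{2\lambda_i}|p_i^0|^2$, where $(p_i^0)$ is unitarily equivalent to $(\sqrt{j!/\gamma!}\,y^\gamma)_\gamma$. Consider
$$s\mapsto-\log\operatorname{vol}\{\textstyle\sum e^{2s\lambda_i}|p_i^0|^2<1\}.$$
This is the logarithm of the Bergman kernel at $0$ of the fibres of a pseudoconvex domain. It is therefore convex, by Berndtsson's theorem that such a logarithm is psh [Be].

Each $|p_i^0|^2$ has mean $1/N_j$ on the unit sphere, so the derivative at $s=0$ is $2\sum\lambda_i/\nu_j$. Also $\Delta_j\le n^{jN_j/2}e^{\sum\lambda_i}$. This proves (2.7).

*Step 2.* Fix a smooth point $P$ where the Wronskian is nonzero. After a unitary change, the $f_i$ split into blocks $j=0,\dots,l$. The sections of block $j$ vanish to order $j$ at $P$, and their leading forms are a basis of the forms of degree $j$. Then $|\operatorname{Wr}(P)|=\prod\Delta_j$, and still $\sum|f_i|^2\le Ne^{2m\phi}$.

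For $j\ge1$, apply (OT) on a smooth affine neighbourhood of $P$, with
$$k_j=\lceil2nm/j\rceil,\qquad\Phi=2k_j\phi,\qquad\Psi=\frac nj\log\frac{\sum_{\text{block }j}|f_i|^2}{Ne^{2m\phi}} .$$
Non-smooth $\phi$ is handled by decreasing smooth psh approximation and Fatou's lemma. The resulting $L^2$ forms extend to $X_{\rm reg}$. With (2.7) we obtain
$$\Delta_j\le(Ne^{2m\phi(P)})^{N_j/2}\,(Ck_j^{n+2}\mathcal B_\phi(P))^{\nu_j/2}.$$
For $j=0$ the first factor alone is a bound.

Now multiply over $j$. We have $\sum\nu_j=\nu$ and $N^{N/\nu}\le C$. By concavity of the logarithm, $\sum(\nu_j/\nu)\log k_j\le\log(1+2/\tau)$. The lemma follows. ∎

For $u:\mathcal D\to\mathbb R$ and rational $\tau\in(0,1/2]$, define
$$W_\tau u(x)=\limsup_{m}\ \frac1{mN}\log\sup\big\{|\operatorname{Wr}(f_1,\dots,f_N)|_x:\ f_i\in R_m,\ |f_i|\le e^{mu}\text{ on }\mathcal D\big\}.$$
Here $m$ runs through the factorials and $l=(n+1)\tau m$.

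**Proposition 2.4.** *For each metric $\phi$ on $L$ there is a metric $\phi_\tau$ on $(1-\tau)L$ such that*
$$\phi_\tau\le\phi+\tfrac\tau2\log\mathcal B_\phi+C\tau\log(1/\tau)\ \text{ a.e.},\qquad\phi_\tau^\sharp\ge W_\tau\phi^\sharp .$$

*Proof.* Let $\phi_\tau$ be the largest psh metric satisfying the first inequality. It is bounded below by $(1-\tau)\phi-\text{const}$, and bounded above by (1.1). Lemma 2.3 gives $\|\operatorname{Wr}(e_I)\|_{\phi_\tau}\le\prod_{i\in I}\|e_i\|_\phi$ for each set $I$ of $N$ indices.

Let $|s|^{\max}=\sup_x|s|_xe^{-m\phi^\sharp(x)}$, where $x$ runs over the Gauss extensions of divisorial valuations of $X_{\mathbb C}$. By (2.3), this is the scalar extension of the *maximal norm* attached to the filtration by minima. Boucksom–Jonsson [BoJ, Theorem D] prove that a filtration is asymptotically equivalent to its maximal norm. That is, $|\cdot|^{\max}\le|\cdot|_\phi$ and
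$$\log\det\nolimits_{R_m}(|\cdot|_\phi/|\cdot|^{\max})=o(m^{n+1}).$$
So the norms they induce on $\bigwedge^NR_m$ agree up to $e^{o(mN)}$.

If $|f_i|\le e^{m\phi^\sharp}$ on $\mathcal D$, it follows that $f_1\wedge\dots\wedge f_N=\sum c_Ie_I$ with $|c_I|\prod_I\|e_i\|_\phi\le e^{o(mN)}$. Since each $\operatorname{Wr}(e_I)$ is integral, we get $|\operatorname{Wr}(f)|_x\le\exp(mN\phi_\tau^\sharp(x)+o(mN))$. ∎

### 2.3. A substitute for semipositivity

For nonzero $g_1,\dots,g_r\in R_M$, define on $\mathcal D$
$$\kappa(x)=\max_{|I|=n+1}\log\Big|\frac{J(g_I)}{\prod_{i\in I}g_i}\Big|_x,\qquad\Omega(x)=\max_{i,j}\log|g_i/g_j|_x .$$

**Proposition 2.5.** *Let $r,M\le\Gamma$, with $\Gamma\ge2$. Let $\chi$ be a metric on $L$ with $\int_{X_\iota}e^{-2\chi}\ge1$ for all $\iota$. If*
$$\chi^\sharp+\kappa\ge T+\Omega/\Gamma\quad\text{on }\mathcal D,$$
*then $T\le C\log\Gamma$.*

*Proof.* Assume $T\ge0$. For a metric $\phi$ on $L$, let $\phi^+$ be the usc envelope of the metrics
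$$\phi_\tau+\tau\chi-\tau(T-1),\qquad\tau\in\mathbb Q\cap(0,1/2].$$
We compare the growth of the iterates of $\phi\mapsto\phi^+$ on $X_\iota$ and on $\mathcal D$.

*Step 1: growth on $X_\iota$.* Put $\lambda=\chi+\frac12\log\mathcal B_\phi$, so that $\int e^{2\lambda}d\mu_\chi\le1$. Almost everywhere,
$$\phi^+-\phi\le\sup_\tau\tau\big(\lambda-T+C\log(1/\tau)\big)\le e^{2\lambda-T}+Ce^{-T/C}.$$
Hence $\phi^+$ is a metric, by (1.1), and
$$\int_{X_\iota}(\phi^+-\phi)\,d\mu_\chi\le Ce^{-T/C}.\tag{2.8}$$

*Step 2: growth on $\mathcal D$.* For rational $p$ in the open simplex $\{p_i>0,\ \sum p_i=1\}\subset\mathbb R^r$, put
$$G(p)=\sum\log p_i,\qquad\psi_p=G(p)+\frac1M\sum p_i\log|g_i|,\qquad S(\phi)=\inf_{x,p}\,(\phi^\sharp-\psi_p)(x).$$
The number $S(\phi)$ is finite, by (2.4) and $G\le0$.

Fix $x$ and $p$, and choose $I$ computing $\kappa(x)$. For a small rational $\eta$ fixed below, put
$$\tau=\eta\min p_i,\qquad p^*=(1-\tau/\Gamma)\,p+(\tau/\Gamma)(1/r,\dots,1/r).$$
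For divisible $m$, and for $\gamma\in\mathbb N^I$ with $|\gamma|=l$, put
$$p^\gamma=p^*+M\tau\big((n+1)\gamma/l-\mathbf 1_I\big).$$
These points have average $p^*$, and $|p_i^\gamma/p_i-1|\le C\Gamma\eta$. Using $\log(1+s)\ge s-s^2$ for $|s|\le1/2$, we find
$$\operatorname{avg}_\gamma G(p^\gamma)-G(p)\ge\frac\tau\Gamma\Big(\sum\frac1{rp_i}-r\Big)-C\Gamma^3\eta^2\ge\frac\eta{\Gamma^2}-\tau-C\Gamma^3\eta^2 .$$
Choose $\eta$ comparable to $c\,\Gamma^{-5}$, with $c$ small. The right side is then at least $\epsilon-\tau$, where $\epsilon=c'\Gamma^{-7}$.

Multiply the monomial $\prod g_i^{mp_i^\gamma/M}$ by a scalar of absolute value just below $e^{m(G(p^\gamma)+S(\phi))}$. The resulting section is bounded by $e^{m\phi^\sharp}$ on $\mathcal D$. By (2.6),
$$W_\tau\phi^\sharp(x)\ge S(\phi)+G(p)+\epsilon-\tau+\frac1M\sum p_i^*\log|g_i|_x+\tau\kappa(x).$$
Replacing $p^*$ by $p$ costs at most $\tau\Omega(x)/\Gamma$. So the hypothesis gives
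$$W_\tau\phi^\sharp(x)+\tau\chi^\sharp(x)-\tau(T-1)\ge S(\phi)+\psi_p(x)+\epsilon.$$
By Proposition 2.4, $S(\phi^+)\ge S(\phi)+\epsilon$.

*Step 3.* Iterate $k$ times, starting from $\chi$. By Step 2, $S$ increases by at least $k\epsilon$. By (2.8) and (1.1), the $k$-th iterate is at most $\chi+kCe^{-T/C}+O(1)$. So $S$ increases by at most $kCe^{-T/C}+O(1)$. Letting $k\to\infty$ gives $\epsilon\le Ce^{-T/C}$. ∎

### 2.4. Logarithmic forms of bounded degree

A log resolution would supply suitable sections $g_i$, but without a polynomial bound on their degrees. We use instead a valuative form of Collins' cylindrical decomposition, closing under derivatives as in Thom's lemma.

A finite set of polynomials has *size* $\le\Gamma$ if its cardinality and all its degrees are $\le\Gamma$. An element algebraic over $\mathbf k(z)=\mathbf k(z_1,\dots,z_k)$, with $k\le n$, has size $\le\Gamma$ if its irreducible equation has total degree $\le\Gamma$. By subadditivity of the Weil height over $\mathbf k(z)$, the following holds in an extension of degree $\le\Gamma$: sums and products of at most $\Gamma^C$ elements of size $\le\Gamma^C$ have size $\le\Gamma^{C'}$. Throughout, $\Gamma\ge2$.

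**Lemma 2.6.** *Let $[F':\mathbf k(z)]\le\Gamma$, and let $f_1,\dots,f_r\in F'^\times$ have size $\le\Gamma$, with $r\le\Gamma$. There is a set $\mathcal P\subset\mathbf k[z]\setminus0$ of size $\le\Gamma^C$ with the following property. If two absolute values $y,y'$ of $\mathbf k(z)$ agree on $\mathcal P$, then each extension $x$ of $y$ to $F'$ agrees on all the $f_i$ with some extension $x'$ of $y'$.*

*Proof.* Take a prime $p$ with $r\Gamma<p\le2r\Gamma$. For $b\in\mathbb F_p$, lift $(1,b,\dots,b^{r-1})$ to an integer vector $\gamma_b\in[0,p)^r$. Any $r$ of these vectors are linearly independent. Let $\mathcal P$ consist of the nonzero coefficients of the irreducible equations of the monomials $f^{\gamma_b}$.

By the Newton polygon, for each $b$ some extension $x'_b$ of $y'$ agrees with $x$ on $f^{\gamma_b}$. There are at most $\Gamma$ extensions, so one of them occurs for $r$ values of $b$. It agrees with $x$ on every $f_i$. ∎

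**Lemma 2.7.** *Every $\mathcal P\subset\mathbf k[z]\setminus0$ of size $\le\Gamma$ lies in a set $\mathcal G\subset\mathbf k[z]\setminus0$ of size $\le\Gamma^C$ with the following property. For each divisorial $y$ on $\mathbf k(z)$ there are a divisorial $y'$ agreeing with $y$ on $\mathcal G$, and $P_1,\dots,P_k\in\mathcal G$, such that*
$$\Big|\frac{d\log P_1\wedge\dots\wedge d\log P_k}{dz}\Big|_y\ge\frac1{|dz|_{y'}} .$$

*Proof.* We use induction on $k$, the case $k=0$ being empty. Write $z=(z',z_k)$ and $\partial=\partial/\partial z_k$. Let $\mathcal G_k$ consist of $z_k$, the members of $\mathcal P$, and all their nonzero iterated $\partial$-derivatives.

For each root $\xi\in\overline{\mathbf k(z')}$ of a member of $\mathcal G_k$, apply Lemma 2.6 to $\mathbf k(z',\xi)$ and the nonzero elements $P(z',\xi)$, $P\in\mathcal G_k$. Apply the induction hypothesis to the union of the resulting sets, obtaining $\mathcal G'$. Put $\mathcal G=\mathcal G_k\cup\mathcal G'$.

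Extend $y$ to an algebraic closure. Choose the root $\xi$ that minimizes $\rho=|z_k-\xi|_y$. Every root $\xi'$ then satisfies $|z_k-\xi'|_y=\max(\rho,|\xi-\xi'|_y)$. Factoring $P$, we get
$$|P|_y=\max_j|\partial^jP(z',\xi)|_y\,\rho^j\qquad(P\in\mathcal G_k).\tag{2.9}$$

Induction gives $P_1,\dots,P_{k-1}$ and a divisorial $y_0'$ on $\mathbf k(z')$. By Lemma 2.6, extend $y_0'$ to $\mathbf k(z',\xi)$ so that it agrees with $y$ on all the $P(z',\xi)$. Take its Gauss extension with $|z_k-\xi|=\rho$, and let $y'$ be the restriction to $\mathbf k(z)$. By (2.9), $y'$ agrees with $y$ on $\mathcal G$. Moreover $|dz|_{y'}=\rho\,|dz'|_{y_0'}$.

Finally take $P\in\mathcal G_k$ having $\xi$ as a root. Taylor expansion at $z_k$ gives $|P|_y\le\max_{j\ge1}|\partial^jP|_y\rho^j$. Hence some nonzero $P_k=\partial^jP$ satisfies $|\partial P_k/P_k|_y\ge1/\rho$. This completes the induction. ∎

### 2.5. A reference point adapted to the filtration

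When $X$ is not K-stable, $D$ does not control the distance from our filtration to the trivial one. We therefore replace $o$ by another point. For $v\in\mathcal D$, put
$$a(x)=\sup_{m,\ 0\ne s\in R_m}\frac1m\log\frac{|s|_x}{|s|_v},\qquad a_+=1+\max(a,0).$$
Put also $\varphi=\phi_0^\sharp-\ell\ge0$.

**Proposition 2.8.** *There is $v\in\mathcal D$ with the following properties.*

1. *For all $x$ and all $0\ne s\in R_m$, we have $\big|\log(|s|_x/|s|_v)\big|\le Cm\,a_+(x)$.*
2. *We have $\varphi(v)\le D+C$. For infinitely many factorials $m$, every subspace $Y\subset R_m$ satisfies*
$$\log\det\nolimits_Y(|\cdot|_{\phi_0}/|\cdot|_v)\le-m\ell\dim Y+Cmr_m(D+1).$$
3. *We have $\varphi\ge a_+/2-C(D+1)$.*
4. *There are $m_0\le\Lambda^C$ and $s_0,\dots,s_n\in R_{m_0}$, with $|s_i|_v=1$, such that the $z_i=s_i/s_0$ have algebraically independent residues at $v$.*

*Proof.* Put $\mathcal F=\varphi+\beta$. By Lemma 2.2, $0\le\mathcal F\le2\varphi+D$, so $0\le\inf\mathcal F\le D$. We first show that (1)–(3) hold whenever $\mathcal F(v)\le\inf\mathcal F+2n+1$.

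(1) Let $s\in R_k$, $a=a(x)$ and $\lambda=\frac1k\log(|s|_x/|s|_v)\le a$. The subspace $s^{m/2k}R_{m/2}\subset R_m$ has asymptotic density $2^{-n}$. On it, $|\cdot|_x\le e^{m(a+\lambda)/2}|\cdot|_v$. Hence
$$\beta(x)-\beta(v)\le a-2^{-n-1}(a-\lambda).$$
Also $\varphi(x)-\varphi(v)\le a$. Adding, we get $-C\le2a-2^{-n-1}(a-\lambda)$. This gives $a\ge-C$ and (1).

(2) The first claim follows from $\beta\ge0$. By (2.4), the norm $e^{m\varphi(v)+m\ell}|\cdot|_{\phi_0}$ dominates $|\cdot|_v$. Their logarithmic determinant ratio on $R_m$, divided by $mr_m$, has limit
$$\varphi(v)+D-\beta(v)\le2D+C.$$
The ratio on $Y$ is at most the ratio on $R_m$. As $\varphi(v)\ge0$, the claim follows.

(3) Choose $s$ as in (1) with $\lambda\ge a-1$. Take $Y=s^{(1-\eta)m/k}R_{\eta m}$, which has density $\eta^n$. By (1), on $Y$ we have $|\cdot|_x\ge e^{m(a-1-C\eta a_+)}|\cdot|_v$. By (2), some $0\ne f\in Y$ satisfies $|f|_{\phi_0}\le e^{-m\ell+Cm\eta^{-n}(D+1)}|f|_v$. Apply (2.4) to $f$, with $\eta$ a small rational constant.

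(4) Choose $v'$ with $\mathcal F(v')\le\inf\mathcal F+1$. Take relative coordinates $y$ centred at a general point of the component defining $v'$. Each $s\in R_m$ expands there as $\sum f_\gamma y^\gamma(dy)^{-m}$, and $|s|_{v'}=\max|f_\gamma|$.

Let $v$ be the Gauss point of the polydisc of radius $e^{-1}$, so that
$$|s|_v=e^{nm}\max|f_\gamma|e^{-|\gamma|}\le e^{nm}|s|_{v'}.$$
Then $\mathcal F(v)\le\mathcal F(v')+2n$, and (1)–(3) hold for $v$.

By (1) for $v'$, we have $|s|_v\ge e^{-Cm}|s|_{v'}$. So the maximum defining $|s|_v$ is attained only for $|\gamma|\le Cm$. The reduction of $R_m$ at $v$ is therefore an $r_m$-dimensional space of polynomials of degree $\le Cm$ in $y/t$.

Suppose that the ratios of these polynomials have transcendence degree $<n$. Then a general affine hyperplane dominates the image of the map they define. Restriction to this hyperplane is injective, so $r_m\le(Cm)^{n-1}$.

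On the other hand, Ambro–Ito [AI] prove that $V\le n!\,\epsilon_1\cdots\epsilon_n$. Here $\epsilon_1\ge\dots\ge\epsilon_n$ are the successive minima of $L$ at a very general point, $\epsilon_1$ is the largest asymptotic multiplicity, and $\epsilon_n$ is the Seshadri constant. As $\epsilon_1\le n(n+1)$, we get $\epsilon_n\ge V/C$.

By Kawamata–Viehweg vanishing on the blow-up of this point, $mL=K_X+(m+1)L$ generates $j$-jets there when $(m+1)\epsilon_n>n+j$. Thus $r_m\ge(Vm/C)^n$ for $m\ge C/V$. This exceeds $(Cm)^{n-1}$ for some $m=m_0\le\Lambda^C$, which proves (4). ∎

Fix these data, and put
$$J=J(s_0,\dots,s_n),\qquad q=s_0^{n+1}J\in R_{m_1},\qquad m_1=2(n+1)m_0-1.$$
Then $|J|_v=|q|_v=1$. For a function $u$ on $\mathcal D$, write
$$b=\tfrac1{m_1}\log|q|,\qquad\bar u=u-b,\qquad\delta=m_1\bar a\ge0 .$$
The function $\delta$ is the sum of the non-negative terms $(n+1)(m_0a-\log|s_0|)$ and $(\deg J)a-\log|J|$. Since $dz=J/s_0^{n+1}$, this and Proposition 2.8(1) give
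$$|z_i|\le e^\delta,\qquad\big|\log|dz|+a\big|\le\delta,\qquad\big|\log|dz|+b\big|\le2\delta,\qquad\delta\le Cm_1a_+.\tag{2.10}$$

### 2.6. Approximation in bounded degree

The following is a version of Demailly's approximation theorem [De], made relative to $v$.

**Lemma 2.9.** *Let $u:\mathcal D\to\mathbb R$ be a supremum of functions $\frac1k\log|\sigma|$ with $\sigma\in R_k$, and let $m_1\mid m$. There are at most $r_{m+m_1}$ nonzero sections $h_j\in R_{m+m_1}$ such that $H=\max_j\log|h_j/q^{m/m_1+1}|$ satisfies*
$$m\bar u-1\le H\le m\bar u+\delta+a\quad\text{on }\mathcal D.$$

*Proof.* On the subspace of $R_{m+m_1}$ where it is finite, consider the norm
$$\|h\|=\sup_{w\in\mathcal D}|h|_w\,e^{-mu(w)-(m_1+1)a(w)}.$$
It dominates a multiple of $|\cdot|_v$. So it has an almost orthonormal basis $(h_j)$, with $\|h_j\|\le1$ and $\max|c_j|\le e^{1/2}\|\sum c_jh_j\|$. The upper bound for $H$ is immediate.

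For the lower bound, fix $x$, and fix $\sigma$ with $\frac1k\log|\sigma|\le u$. It suffices to find $h$ with
$$\|h\|\le e^{1/2},\qquad|h|_x\ge|\sigma|_x^{m/k}|q|_x .$$
The sections $\sigma,s_i$ are defined over a small punctured disc with coordinate $\zeta=t^{1/p}$, for some $p\ge2$. Put $|s|^2=\sum|s_i|^2$ and
$$\Phi=\tfrac{2m}k\log|\sigma|+2(n+1)\log|s|^2.$$
Let $\mathcal H$ be the Hilbert space of twisted holomorphic top forms $h\wedge d\zeta$ on $X_{\rm reg}\times\mathbb D^*$ that are $L^2$ for $e^{-\Phi}$. Such $h$ have poles of bounded order at $\zeta=0$, so they define elements of $R_{m+m_1}$. Integrability along the divisor defining $w$ gives
$$|h|_w\le|\zeta|_w^{-1}\,|\sigma|_w^{m/k}\max_i|s_i|_w^{2(n+1)}.$$
Hence $\|h\|\le e^{1/2}$ for all $h\in\mathcal H$.

Consider a general point $(P,\zeta_0)$. Let $\Psi$ be $(n+1)\log(\operatorname{dist}^2+|\zeta-\zeta_0|^2)$ minus a constant, where $\operatorname{dist}$ is the chordal distance in $\mathbb P^n$ from $[s]$ to $[s(P,\zeta_0)]$. Then $\Phi+2\Psi$ is psh.

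Apply (OT) on the Stein complement of a hypersurface containing the zeros of $\sigma s_0$ and the other poles of $\Psi$. The $L^2$ forms extend across this hypersurface. So the Bergman kernel of $\mathcal H$ is at least a constant times $|\sigma|^{2m/k}|s|^{2(n+1)}|J|^2$.

The germs of elements of $\mathcal H$ generate a free $\mathbb C\{\zeta\}$-module of finite rank, with a basis $h_i'\in\mathcal H$. By the maximum principle, the coefficients of a unit vector of $\mathcal H$ in this basis are uniformly bounded near $\zeta=0$. So there the kernel is at most a constant times $\sum|h_i'|^2$. Comparing orders along the divisor defining $x$ shows that some $h_i'$ is as required. ∎

### 2.7. Proof of Theorem 1.2

Call a metric $\phi$ on $L$ *controlled* if
$$\int_{X_\iota}\max(\phi-\phi_0+\ell,\,0)\,e^{-2\phi_0}\le C\quad\text{for all }\iota.$$
The metric $\phi_0-\ell$ is controlled, and so is the maximum of two controlled metrics. If $\phi$ is controlled, so is $\phi_\tau/(1-\tau)$. Indeed, as $\ell\ge0$,
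$$\phi_\tau-(1-\tau)(\phi_0-\ell)\le(\phi-\phi_0+\ell)+\tau\big(\phi_0+\tfrac12\log\mathcal B_\phi\big)+C,$$
and $\mathcal B_\phi$ has mass $\le1$. We use these operations three times in all.

**Step 1: small coordinates.** Let $m=2m_0l$ be as in Proposition 2.8(2), so that $\tau=\tau_0:=1/(m_1+1)$. Fix $i$, and let $Y$ be spanned by the sections $s_i^ls^\gamma$ with $|\gamma|=l$. These are orthonormal for $v$. By (2.6), their Wronskian is $\pm(s_i^{n+1}J)^\nu$.

Take a $|\cdot|_{\phi_0}$-orthogonal basis of $Y$ with norms in $[e^{-m\ell-1},e^{-m\ell}]$. By (2.4), its members are bounded by $e^{m\varphi}$ on $\mathcal D$. Since $r_m\le Cm_0^nN$, Proposition 2.8(2) gives
$$\frac{W_{\tau_0}\varphi}{1-\tau_0}\ge Q-\Theta,\qquad Q:=\frac1{m_1}\max_i\log|s_i^{n+1}J|,$$
for an integer $\Theta$ with $1+\varphi(v)\le\Theta\le\Lambda^C(D+1)$.

Put $u=\max(\varphi,Q-\Theta)$. By Proposition 2.4, $u\le\phi^\sharp$ for a controlled $\phi$. Since $Q\ge b$ and $u\le u(v)+a$, we have
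$$-\Theta\le\bar u\le\Theta+\delta/m_1.\tag{2.11}$$

**Step 2: thickening a point.** Let $\theta\le1/2$ be the reciprocal of an integer, to be chosen later. Fix $x\in\mathcal D$ and put $\Xi=\delta(x)+m_1\Theta$. Choose a rational $\rho\in[5\Xi/\theta^2,\,6\Xi/\theta^2]$.

Let $\mathcal A_j=q^{-j}R_{jm_1}$ and $\partial_i=\partial/\partial z_i$. We have $\partial_if=\pm\, df\wedge\bigwedge_{k\ne i}dz_k/dz$. Counting poles shows that $\partial_i\mathcal A_j\subset\mathcal A_{j+2}$, and (2.2) gives $|\partial_if|_v\le|f|_v$. Therefore
$$|\partial^\gamma f|_x\le e^{(j+2|\gamma|)\delta(x)}|f|_v\qquad(f\in\mathcal A_j).\tag{2.12}$$
So the Taylor series $\mathsf Tf=\sum\partial^\gamma f\,\mathsf Z^\gamma/\gamma!$ converges at radius $e^{-\rho}$. Its Gauss norm
$$|f|_w=\max_\gamma|\partial^\gamma f|_x\,e^{-\rho|\gamma|}\ \ge|f|_x\qquad(f\in\mathcal A_j)$$
extends to an absolute value $w$ on $F$. It is divisorial, since $\mathsf T(F)$ lies in a finite extension of $F(\mathsf Z)$ and the Gauss norm is divisorial on $F(\mathsf Z)$.

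By (2.12), $\delta(w)\le\delta(x)$. Each $\partial_i$ has $w$-norm at most $e^\rho$, so $|dz|_w\ge e^{-n\rho}$. Thus (2.10) gives
$$\delta(w)+a(w)\le2\delta(x)+n\rho\le C\Xi/\theta^2.\tag{2.13}$$

**Step 3: the Wronskian at $x$ sees $w$.** Put $\tau=\theta/((n+1)m_1)$. We claim that
$$\frac{W_\tau u(x)}{1-\tau}\ge b(x)+\bar u(w)-C\theta\,\Xi.\tag{2.14}$$

Take a divisible $m=(j+l)m_1$, where $l=\theta(j+l)$. By taking powers of a section, choose $f\in\mathcal A_j$ with
$$|q^jf|\le e^{jm_1u}\ \text{ on }\mathcal D,\qquad|f|_w\ge e^{jm_1(\bar u(w)-\theta)}.$$
For $|\gamma|\le l$, the sections
$$t^{lm_1\Theta}\,q^{j+l}fz^\gamma\qquad\text{and}\qquad t^{m\Theta}\,q^{j+l}z^\gamma\tag{2.15}$$
lie in $R_m$ and are bounded by $e^{mu}$ on $\mathcal D$.

Write $\mathsf Tf=\sum c_\gamma\mathsf Z^\gamma$. Let $\alpha$ be the lexicographically least exponent at which $|f|_w$ is attained. We have $|f|_v\le e^{jm_1\Theta}$, so (2.11) and (2.12) give
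$$(\rho-2\delta(x))\,|\alpha|\le j\,(\delta(x)+3m_1\Theta)\le3j\,\Xi.$$
Hence $|\alpha|\le\theta l$, and $N':=\binom{n+l-|\alpha|}n\ge(1-n\theta)N$.

Consider the $l$-jets of the following $N$ series:
$$\mathsf Tf\cdot\mathsf Z^\gamma\quad(|\gamma|\le l-|\alpha|),\qquad\qquad\mathsf Z^\gamma\quad(|\gamma|\le l,\ \gamma\notin\alpha+\mathbb N^n).$$
Their determinant is $\pm\det(c_{\alpha+\gamma'-\gamma})_{\gamma,\gamma'}$, of order $N'$. The rescaled entries $c_{\alpha+\gamma'-\gamma}\,t^{\rho(|\gamma'|-|\gamma|)}/c_\alpha$ are integral at $x$, and their reduction is unitriangular. So the determinant has absolute value $|c_\alpha|_x^{N'}\ge|f|_w^{N'}$.

Now $\mathsf Z_i=\mathsf Tz_i-z_i$. So each $\mathsf Z^\gamma$ is an $F$-combination of the $\mathsf T(z^{\gamma'})$, with coefficients of absolute value $\le e^{l\delta(x)}$ at $x$. By multilinearity, some $N$ of the sections (2.15) satisfy
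$$\log|\operatorname{Wr}|_x\ge mNb(x)+\nu\log|dz|_x+N'\log|f|_w-Nl\,\Xi-(N-N')m\Theta .$$
Divide by $mN(1-\tau)$, and use (2.10) and $|\bar u(w)|\le\Xi$. This proves (2.14).

**Step 4: the sections $g_i$.** Apply Lemma 2.9 to $u$ with $m=m_1/\theta^3$, obtaining a function $H$. Apply it also to $a$ with $m=m_1$, obtaining $H'$. Consider the rational functions that occur in $H$ and $H'$, together with $q\,(dz)^{m_1}$.

Each of these is a ratio of sections of degree $\le(\Lambda/\theta)^C$. Since $r_k\le Ck^n$, a dimension count gives an equation over $\mathbf k[z]$ of degree $\le(\Lambda/\theta)^C$ for each of them. Also $[F:\mathbf k(z)]\le m_0^nV$.

Apply Lemma 2.6 to these functions, and then Lemma 2.7. Homogenize the polynomials in $\mathcal G\cup\{1\}$ by a common power of $s_0$, and normalize them at $v$. We get $g_1,\dots,g_r\in R_M$ with $|g_i|_v=1$ and $r,M\le(\Lambda/\theta)^C$. These sections do not depend on $x$.

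By the two lemmas, for each $x$ there is $x'\in\mathcal D$ with
$$H(x')=H(x),\quad H'(x')=H'(x),\quad\Omega(x')=\Omega(x),\quad b(x')\le b(x)+\kappa(x).\tag{2.16}$$
For the last inequality, note that $|q\,(dz)^{m_1}|$ is the same at $x$ and $x'$. So $b(x')-b(x)=\log(|dz|_x/|dz|_{x'})$, which Lemma 2.7 bounds by $\kappa(x)$.

**Step 5: conclusion.** Lemma 2.9 for $a$ gives
$$\delta(x)\le H'(x)+1=H'(x')+1\le2\delta(x')+a(x')+1\le Cm_1a_+(x').$$
Hence $\Xi\le\Lambda^{C}(a_+(x')+D)$, with $C$ independent of $\theta$.

Since $H(w)\ge H(x)=H(x')$, Lemma 2.9 for $u$ and (2.13) give $\bar u(w)\ge\bar u(x')-C\theta\,\Xi$. Combining this with (2.14) and (2.16), we obtain
$$\frac{W_\tau u(x)}{1-\tau}+\kappa(x)\ge u(x')-\theta\Lambda^{C}\big(a_+(x')+D\big).$$

A convex combination of $\varphi\ge0$ and Proposition 2.8(3) gives $u\ge\varphi\ge2c\,a_+-(D+1)/4$. Choose $\theta$ with $\theta\Lambda^C\le\min(c,1/4)$ and $1/\theta\le\Lambda^{C'}$. By Proposition 2.8(1), $\Omega(x)=\Omega(x')\le CMa_+(x')$. So for some $\Gamma$ with $r,M\le\Gamma\le\Lambda^{C''}$,
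$$\frac{W_\tau u}{1-\tau}+\kappa\ge\frac\Omega\Gamma-\frac D2-1\quad\text{on }\mathcal D.$$

By Step 1 and Proposition 2.4, $W_\tau u/(1-\tau)\le\psi^\sharp$ for a controlled metric $\psi$. For a suitable $C$, the metric $\chi=\psi+\ell-C$ satisfies $\int_{X_\iota}(\chi-\phi_0)e^{-2\phi_0}\le0$. Jensen's inequality then gives $\int_{X_\iota}e^{-2\chi}\ge1$.

Proposition 2.5 now applies with $T=\ell-D/2-C$, and yields (2.5). This proves Theorem 1.2, and with it Theorem 1.1(1). ∎

## 3. Further discussions

### 3.1. Necessity of the hypothesis and of the logarithm

*Proof of Theorem 1.1(2).* If $X$ is not K-semistable, its K-energy is unbounded below along the ray of a destabilizing test configuration, by the slope formula of [BHJ]. Fix a model over a totally imaginary extension of $K$, and vary the metric at one place. By [Od, Proposition 2.8], $h_K$ changes by a positive multiple of the K-energy. ∎

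*Proof of Theorem 1.1(3).* For a prime $p>n\ge2$, let $\mu_p$ act on $\mathbb P^n$ with weights $(0,1,\dots,n)$. The fixed points are isolated. So the quotient is a Kähler–Einstein toric $\mathbb Q$-Fano variety, with $V=(n+1)^n/p$.

Take its canonical toric model and the volume-normalized Kähler–Einstein metric. By [AB1, Theorem 1.3], $\hat h\ge\frac12\log(1/V)-C$. Here $Z=0$ and $\omega^n=Ve^{-2\phi}$. So (2.1) equals $-\hat h+\frac12\log(V/c)$, which is at most $-\log(1/V)+C$. ∎

*Proof of Corollary 1.3.* The first item follows from Theorem 1.1 and $V\le C$. The second is Theorem 1.2 with $Z=0$. For the third, the height of $\mathbb P^n_{\mathbb Z}$ is positive [AB1, Theorem 1.3], while $V\log(2+1/V)\to0$ as $V\to0$. ∎

### 3.2. What remains open

Theorem 1.1 makes Odaka's intrinsic modular height a real number for every K-semistable $\mathbb Q$-Fano variety over $\overline{\mathbb Q}$. We do not show that some model attains it, nor do we treat the clauses of [Od, Conjecture 3.13] about reductions.

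We also do not obtain the sharp constant conjectured in [AB1]. K-semistable $\mathbb Q$-Fano varieties of dimension $n$ with $V\ge\varepsilon_n$ are bounded [Ji]. So for normal models, Corollary 1.3 reduces that conjecture, in each dimension, to generic fibres lying in a bounded family.
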